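\documentclass[oribibl]{llncs}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{algo}[theorem]{Algorithm}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\tO}{\tilde{O}}

\begin{document}

\title{\Large On Testing Total Unimodularity in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Seymour characterized the totally unimodular matrices by a decomposition
theorem, and in 1990 Truemper used it to test an $r\times c$ matrix for total
unimodularity in $O((r+c)^3)$ time. We give a randomized test that always
answers correctly and takes $O(rc\log^{O(1)}(rc))$ expected time. This is within
a polylogarithmic factor of the time needed to read the entries. When the matrix
fails the test, we find a minimal forbidden submatrix, at the cost of one more
factor equal to its order.
\end{abstract}

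\section{Introduction}

A matrix is {\em totally unimodular} if each of its square submatrices has
determinant $0$, $1$ or $-1$. These are the integer matrices $M$ for which
$\{x : Mx\le b,\ x\ge 0\}$ has integer vertices for every integer vector $b$,
and they account for many of the classical theorems on flows, matchings and
covers. For a survey, see~\cite{Sch86}.

Among the simplest examples are the 0-1 matrices with the {\em consecutive-ones
property}, whose rows can be ordered so that the 1's of each column form an
interval~\cite{FG65}. For these, both of the basic algorithmic questions have
optimal answers. Booth and Lueker recognize them in linear time~\cite{BL76}.
Lindzey and McConnell find one of Tucker's minimal forbidden
submatrices~\cite{Tuck72} in linear time when the property fails~\cite{LM13}.
Replacing the intervals of a line with the paths of a tree leads to the network
matrices, which can be recognized in almost linear time~\cite{Fuj80,BW88}.

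The bounds for the whole class have been much weaker. Seymour showed in 1980
that every totally unimodular matrix is built by 1-, 2- and 3-sums from network
matrices, their transposes, and the matrices of one exceptional
matroid~\cite{Sey80}. This gave the first polynomial-time test. Truemper reduced
the time for an $r\times c$ matrix to $O((r+c)^3)$~\cite{Tru90}, which is, to
our knowledge, the best previous bound. A slower version of his algorithm was
implemented in~\cite{WT13}.

In this paper, we prove the following. The notation $\tO$ hides a fixed power of
the logarithm of the size of the input matrix.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that decides whether an $r\times c$ matrix is
totally unimodular, never errs, and takes $\tO(rc)$ expected time.
\end{theorem}

A {\em minimal forbidden submatrix} is one that is not totally unimodular,
although all of its proper submatrices are. It is square, and its determinant
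certifies a negative answer. Deleting rows and columns one at a time and
applying Truemper's test finds one in $O((r+c)^4)$ time.

\begin{theorem}\label{thm:forbidden}
If an $r\times c$ matrix is not totally unimodular, a minimal forbidden
submatrix can be found in $\tO(krc)$ expected time, where $k\le\min(r,c)$ is the
order of the submatrix that is found.
\end{theorem}

The main obstacle is finding the 3-sums. By solving three random linear systems,
we map the rows and columns to points of a projective plane, so that the sets
that can be split off by a 3-sum appear as lines. A logarithmic number of these
maps suffices to break the matrix into parts that are smaller by a constant
factor, together with a center that needs no further decomposition. Solving the
systems by elimination would be too slow. However, once a matrix has been
decomposed, it can be multiplied by a vector in $\tO(r+c)$ time. We therefore
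decompose the two halves of the matrix first, and use the fast multiplication
that this provides to decompose the whole.

Several of the ingredients have precedents. The reduction of matroid
connectivity to matroid intersection is due to Cunningham and Edmonds
(see~\cite{Sch86}), and the use of random determinants for matroid intersection
is standard (see~\cite{Har09}). Reading connectivity from a random embedding is
an idea of Linial, Lov\'asz and Wigderson~\cite{LLW88}; see also~\cite{CLL13}.
Cutting off the small parts around a highly connected center has analogues
in~\cite{Gro16} for graphs and in~\cite{AF22} for regular matroids.

The bound of Theorem~\ref{thm:main} is nearly optimal when the matrix is given
as an array. The bounds of~\cite{BL76,LM13} are stronger in that they count only
rows, columns and nonzero entries. Whether total unimodularity can be tested in
time nearly linear in that quantity remains open, as does the question of
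whether randomization can be avoided.

\section{Preliminaries}

Let $A$ be an $r\times c$ matrix over $GF(2)$, and let $n=r+c$. The rows and
columns are the {\em elements} of $A$, and $E$ denotes the set of elements. We
regard elements as vectors of $GF(2)^r$: a column stands for itself, and row $i$
stands for the $i$th unit vector. Two elements may stand for the same vector.
Conversely, a family of vectors yields a matrix once a basis has been chosen
among its members. The span of a family $X$ is $\spn X$, and its rank is
$\rk X$. The {\em graph} of a matrix is the bipartite graph on its rows and
columns whose edges are its nonzero entries.

The matrix $A$ is {\em regular} if its 1's can be given signs so that it becomes
a totally unimodular real matrix. It is {\em graphic} if its rows are the edges
of a tree in which the 1's of each column form a path, and {\em cographic} if
its transpose is graphic. These three properties depend only on the matroid of
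linear dependencies of $E$, and are unaffected by repeating a vector, so we also
apply the terms to families of vectors. Graphic and cographic matrices are
regular. Regularity is inherited by transposes, submatrices, subfamilies and
matroid minors. For these facts, see~\cite{Oxl11}. In $\tO(rn)$ time, one can
decide whether $A$ is graphic and, if so, find the tree~\cite{BW88}.

\begin{definition}
For $Y\subseteq E$, let
\[
\lambda(Y)=\rk Y+\rk(E\setminus Y)-\rk E
          =\dim\bigl(\spn Y\cap\spn{E\setminus Y}\bigr).
\]
The set $Y$ is a {\em side} if $\lambda(Y)\le2$. In this case, $T(Y)$ denotes
the set of nonzero vectors of $\spn Y\cap\spn{E\setminus Y}$, of which there are
at most three. A matrix or family is {\em 3-connected} if
$\lambda(Y)\ge\min(2,|Y|,|E\setminus Y|)$ for every $Y$.
\end{definition}

The complement of a side is a side, and so is every set of at most two elements.
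In a 3-connected family of at least four elements, the vectors are distinct and
nonzero, and adding a new nonzero vector from their span preserves
3-connectivity~\cite{Oxl11}.

\begin{lemma}\label{lem:uncross}
Let $X$ and $Y$ be sides of a 3-connected matrix.
\begin{enumerate}
\item If $|X\cap Y|\ge2$, then $X\cup Y$ is a side.
\item If $|Y\setminus X|\ge2$, then $X\setminus Y$ is a side.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim is immediate if at most one element lies outside $X\cap Y$.
Otherwise $\lambda(X\cap Y)\ge2$, and submodularity gives
$\lambda(X\cup Y)\le\lambda(X)+\lambda(Y)-\lambda(X\cap Y)\le2$. For the second
claim, apply the first to $E\setminus X$ and $Y$, and take the complement.
\qed
\end{proof}

\begin{definition}
Let $Y_1,\ldots,Y_p$ be disjoint sides, and let $T_i=T(Y_i)$. Their
{\em pieces} are the families $Y_i\cup T_i$. Their {\em torso} is the family
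obtained from $E$ by replacing every $Y_i$ with $T_i$.
\end{definition}

If $W\subseteq\spn{E\setminus Y_i}$, then
$\spn{W\cup T_i}\cap\spn{Y_i}=\spn{T_i}$, and therefore
\begin{equation}\label{eq:rank}
\rk(W\cup Y_i)=\rk(W\cup T_i)+\rk Y_i-\lambda(Y_i).
\end{equation}

We use the decomposition theory of regular matroids in the following form.

\begin{theorem}\label{thm:Seymour}~\cite{Bry75,Sey80}
\begin{enumerate}
\item Let $K_1$ and $K_2$ be regular families whose spans meet in a space of
dimension at most two. If both families contain every nonzero vector of that
space, then $K_1\cup K_2$ is regular.
\item Let $Y$ be a side of a 3-connected family $E$, with $|Y|\ge4$ and
$|E\setminus Y|\ge4$. Then $Y\cup T(Y)$, with repeated vectors taken once, is
3-connected and isomorphic to a minor of $E$.
\item A 3-connected regular family is graphic, is cographic, has rank five, or
has a side $Y$ such that $Y$ and its complement both have rank at least four.
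\end{enumerate}
\end{theorem}

The first part says that 1-, 2- and 3-sums preserve regularity. In the third,
the case of rank five is the matroid $R_{10}$. The last case is Seymour's
extension of the 3-separation of an $R_{12}$ minor, whose two parts each have
rank four. See also~\cite[Chapter~13]{Oxl11}.

\begin{definition}
A {\em labeling} of $A$ assigns a set $L(e)$ of tokens to each element $e$, so
that $A[u,v]=|L(u)\cap L(v)|\bmod 2$ for every row $u$ and column $v$. It has
{\em width} $w$ if no element receives more than $w$ tokens.
\end{definition}

A labeling of width $w$ allows us to multiply $A$ by a vector over any field of
characteristic two with $O(wn)$ additions. For each token, add the coordinates
of the columns that hold it, and then, for each row, add the totals of its
tokens.

A labeling of $A$ also labels its transpose and its submatrices. A sum of two
labeled matrices is labeled by making their tokens disjoint and taking unions,
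so that the widths add. A matrix of rank one needs only one token. In
particular, appending a row or a column increases the width by at most one.

\begin{lemma}\label{lem:graphicLabels}
A graphic or cographic matrix has a labeling of width $O(\log^2 n)$, which can
be found in $\tO(rn)$ time.
\end{lemma}
\begin{proof}
Assume that the matrix is graphic. Partition the edges of its tree into heavy
paths, so that any path meets $O(\log n)$ of them~\cite{ST83}. Halve each heavy
path recursively, and let the resulting subpaths be the tokens. A row receives
the $O(\log n)$ subpaths that contain it. A column receives $O(\log^2 n)$
subpaths that partition its path.
\qed
\end{proof}

\section{Checking the signs of a matrix, given that its support is regular}

The {\em support} of a matrix with entries in $\{0,1,-1\}$ is the binary matrix
obtained by dropping the signs. It goes back to Camion that a regular matrix has
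only one totally unimodular signing, up to negating rows and columns, and that
chordless cycles determine it~\cite{Cam65,Sch86}. We need a fast way to examine
enough of these cycles.

Call a cycle of the graph of a matrix {\em good} if its entries sum to a
multiple of four. The submatrix on a chordless cycle has determinant $0$ if the
cycle is good, and $\pm2$ otherwise.

\begin{lemma}\label{lem:signs}
Let $M$ be a matrix with entries in $\{0,1,-1\}$, with $n$ rows and columns and
$z$ nonzero entries. If its support is regular, then we can decide whether $M$
is totally unimodular in $O((n+z)\log n)$ time.
\end{lemma}
\begin{proof}
Find a depth-first forest of the graph of $M$, and process the vertices in
postorder. Each vertex keeps a pointer to its highest neighbor among those of
its proper ancestors that have been processed, if there is one. To process $u$,
we redirect to $u$ the pointer of every descendant that is adjacent to $u$.
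After this, the pointers lead from every descendant of $u$ to $u$.

Let $v$ be a descendant that is adjacent to $u$ and is not its child. Before $u$
was processed, $v$ pointed to some $v'$. Let $C_{uv}$ be the cycle that goes
from $u$ to $v$ to $v'$, and then follows the new pointers back to $u$. The
vertex $v$ has no neighbor on the tree path strictly between $v'$ and $u$. Each
later vertex of the cycle points to its highest neighbor on the tree path up to
$u$. Therefore, $C_{uv}$ is chordless.

Among the edges of $C_{uv}$, the edge $uv$ is the unique one whose ends differ
most in depth, so these cycles are linearly independent over $GF(2)$. There is
one for each non-tree edge, so they are a basis of the cycle space.

If one of them is not good, $M$ is not totally unimodular. Suppose that all are
good, and let $M^*$ be a totally unimodular signing of the support. The cycles
are good in $M^*$ as well. Changing a sign changes a sum by two modulo four, so
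the edges where $M$ and $M^*$ differ meet each cycle of the basis an even number
of times. These edges therefore form a cut. Negating the rows and columns on one
shore turns $M^*$ into $M$, so $M$ is totally unimodular.

There is one pointer change for each edge, and at most one query for the sum of
entries along a path of pointers. Dynamic trees support each of these in
$O(\log n)$ amortized time~\cite{ST83}.
\qed
\end{proof}

\section{Finding Sides}\label{sect:sides}

Throughout this section, $A$ is a 3-connected matrix with $n>1200$ elements, and
a labeling of $A$ of width $w$ is given. Since its vectors are distinct,
$r\ge3$.

\subsection{The sides that avoid a given set}

\begin{definition}
For $S\subseteq E$, an {\em $S$-line} is a side that is maximal among the sides
disjoint from $S$. It is {\em long} if it has at least four elements.
\end{definition}

By Lemma~\ref{lem:uncross}, any two elements outside $S$ lie on exactly one
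$S$-line. Every long $S$-line contains a row. Indeed, a side $Y$ that contains
no row has $\rk Y=\lambda(Y)\le2$, so it has at most three elements.

Let $x_e$, for $e\in E$, and $y_{s,i}$, for $s\in S$ and $i\in\{1,2,3\}$, be
indeterminates over $GF(2)$. Let $G=\sum_{e\in E}x_e\,ee^T$, and let $g$ be the
$r\times3$ matrix whose $i$th column is $\sum_{s\in S}y_{s,i}\,s$. In the
formulas below, a set of elements also denotes the matrix that has their vectors
as columns. For a set $Y$ of three elements outside $S$, let
\[
\Delta_Y=\det\begin{pmatrix}G&g\\ Y^T&0\end{pmatrix}.
\]

\begin{lemma}\label{lem:det}
The polynomial $\Delta_Y$ has degree at most $r$. It is the zero polynomial if
and only if $Y$ is contained in an $S$-line.
\end{lemma}
\begin{proof}
Let $D$ be the diagonal matrix of the $x_e$. Then
\[
\begin{pmatrix}G&g\\ Y^T&0\end{pmatrix}=
\begin{pmatrix}E&g&0\\ 0&0&I_3\end{pmatrix}
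\begin{pmatrix}DE^T&0\\ 0&I_3\\ Y^T&0\end{pmatrix}.
\]
A nonzero term of the Cauchy-Binet expansion of this product must use the last
six indices. Since the characteristic is two, it follows that
\begin{equation}\label{eq:CB}
\Delta_Y=\sum_{C\subseteq E,\ |C|=r-3}
\det(C\ \,g)\,\det(C\ \,Y)\prod_{e\in C}x_e .
\end{equation}
This gives the degree bound.

Suppose that $Y\subseteq Z$, where $Z$ is disjoint from $S$, and that the term
of some $C$ is nonzero. Then $|C\cap Z|+3\le\rk Z$. Since the columns of $g$ are
combinations of elements of $S$, we also have
$|C\setminus Z|+3\le\rk(E\setminus Z)$. Adding these gives $\lambda(Z)\ge3$.
Thus $\Delta_Y=0$ if $Y$ is contained in an $S$-line.

Conversely, suppose that $\lambda(Z)\ge3$ whenever
$Y\subseteq Z\subseteq E\setminus S$. Then $\rk Y=3$, and every partition
$(X,X')$ of $E\setminus(S\cup Y)$ satisfies
\[
\bigl(\rk(X\cup S)-\rk S\bigr)+\bigl(\rk(X'\cup Y)-\rk Y\bigr)\ge r-\rk S .
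\]
By the matroid intersection theorem~\cite{Edm70}, the minimum of the left-hand
side is the size of a largest $C_0\subseteq E\setminus(S\cup Y)$ that is
independent both modulo $\spn S$ and modulo $\spn Y$. For this set,
$C_0\cup Y$ is independent and $C_0\cup S$ spans the whole space. Adding
elements of $S$ to $C_0$ therefore gives a set $C$ such that $C\cup Y$ is a
basis. For the same reason, $C\cup S'$ is a basis for some set $S'$ of three
elements of $S$. Assign 0's and 1's to the $y_{s,i}$ so that $g=S'$. The
monomial of $C$ then has a nonzero coefficient in~(\ref{eq:CB}).
\qed
\end{proof}

We use the following form of Wiedemann's algorithm~\cite{Wie86,CEK02}. Let an
$r\times r$ matrix over a finite field with at least $50r^2\log r$ elements be
given by a procedure that multiplies it by a vector. Its determinant, and the
solution of a linear system if it is nonsingular, can be computed without error
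using an expected $\tO(r)$ such multiplications and $\tO(r^2)$ further field
operations.

\begin{algo}\label{alg:lines}
(See Lemma~\ref{lem:lines}.)
\begin{tabbing}
xxx\=xxx\=\kill
longLines($S$)\\
\> Let $F$ be a field of characteristic two with $n^6\le|F|<2n^6$.\\
\> Give the $x_e$ and $y_{s,i}$ independent, uniformly random values in $F$.\\
\> If $G$ is singular, give up.\\
\> For each $e\notin S$, let $\varphi(e)=e^TG^{-1}g$, a vector of $F^3$.\\
\> If these vectors do not span $F^3$, report $E\setminus S$, provided that\\
\>\> it has at least four elements, and stop.\\
\> If two of them are linearly dependent, give up.\\
\> For each row $u\notin S$\\
\>\> Group the other elements $v\notin S$ by the span of $\{\varphi(u),\varphi(v)\}$.\\
\>\> Add $u$ to each group. Report each group that has at least\\
\>\> \quad four elements and contains no earlier row.
\end{tabbing}
\end{algo}

\begin{lemma}\label{lem:lines}
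Algorithm~\ref{alg:lines} can be run in $\tO(wrn)$ time, and the sets it reports
have total size $O(rn)$. Unless it gives up, every long $S$-line is contained in
a reported set. With probability at least $1-1/n$, it reports exactly the long
$S$-lines.
\end{lemma}
\begin{proof}
If $G$ is nonsingular, the value of $\Delta_Y$ is
$\det G\cdot\det(Y^TG^{-1}g)$. It is zero exactly when the three vectors of
$\varphi(Y)$ are dependent. By Lemma~\ref{lem:det}, the image of an $S$-line
thus always has rank at most two. A long one contains a row, so it lies in a
reported set unless the algorithm gives up.

The polynomial $\det G$ has degree $r$. It is nonzero, as can be seen by setting
$x_e=1$ for rows and $x_e=0$ for columns. By the Schwartz-Zippel
lemma~\cite{Sch80}, with probability at least $1-1/n^2$, neither $\det G$ nor
any of the nonzero polynomials $\Delta_Y$ evaluates to zero. Assume that this
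happens. Then three elements have dependent images if and only if they lie on an
$S$-line. If $E\setminus S$ is a side, the images do not span $F^3$, and the
answer is correct. Otherwise, for any two elements outside $S$, there is a third
that is off their line. The images then span $F^3$ and are pairwise independent,
and the groups for $u$ are the $S$-lines through $u$.

Field operations take polylogarithmic time. A multiplication by $G=EDE^T$ takes
$O(wn)$ of them, using the labeling. Wiedemann's algorithm therefore tests $G$
and finds $G^{-1}g$ in $\tO(wrn)$ expected time. We restart it whenever it takes
twice its expected time bound, and give up after $O(\log n)$ attempts, which
happens with probability at most $1/n^2$. Three more multiplications give all of
the $\varphi(e)$. Dependent pairs are detected by normalizing and sorting these
vectors. For each of at most $r$ rows $u$, the groups are found by normalizing
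and sorting the cross products $\varphi(u)\times\varphi(v)$.
\qed
\end{proof}

\subsection{Sides whose torso needs no further decomposition}

Let $\delta=1/300$, so that $\delta n>4$. A set of elements is {\em small} if it
has fewer than $\delta n$ members, {\em huge} if its complement is small, and
{\em balanced} if it is neither.

\begin{definition}\label{def:complete}
Let $Y_1,\ldots,Y_p$, where $p\ge0$, be disjoint sets of at least four elements
each. Their {\em blocks} are the sets $Y_i$, each of {\em weight} three, and the
singletons outside these sets, each of weight one. The collection is
{\em complete} if
\begin{enumerate}
\item each $Y_i$ is a side and is not huge; and
\item whenever a union of blocks is a side, either it or its complement has
total weight at most three.
\end{enumerate}
\end{definition}

For example, a balanced side and its complement form a complete collection.

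\begin{lemma}\label{lem:torso}
If the torso of a complete collection is regular, then it is graphic, is
cographic, or has rank five.
\end{lemma}
\begin{proof}
Let $K$ be the torso with repeated vectors taken once. Since $A$ is 3-connected,
$\lambda(Y_i)=2$ and $|T_i|=3$ for each $i$. By~(\ref{eq:rank}),
$r=\rk K+\sum_i(\rk Y_i-2)$.

Let $(W,W')$ be a partition of $K$ with $\ell=\rk W+\rk W'-\rk K\le2$. Assign
each singleton block to the part that contains its vector. Assign each $Y_i$ to
the part that contains at least two vectors of $T_i$, and hence spans $T_i$. Let
$X$ and $X'$ be the unions of the blocks assigned to $W$ and $W'$. Then
\[
\rk X\le\rk W+\sum_{Y_i\subseteq X}(\rk Y_i-2),
\]
and likewise for $X'$, so $\lambda(X)\le\ell$. The vectors contributed to $K$ by
the blocks of $X'$ lie in $\spn{W'}$. Therefore, $|W\setminus\spn{W'}|$ is at
most the weight of $X$. Also, $|W\cap\spn{W'}|\le2^\ell-1$.

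Suppose that $\ell\le1$. Since $A$ is 3-connected, we may assume by symmetry
that $|X|\le\ell$. If $\ell=0$, this makes $W$ empty. If $\ell=1$, it gives
$|W|\le2$. Equality would mean that one vector of $W$ lies outside the span of
the rest of $K$, which the case $\ell=0$ excludes. Thus $|W|\le\ell$, and $K$ is
3-connected.

Suppose that $\ell=2$. By completeness, we may assume that
$|W\setminus\spn{W'}|\le3$. If $\rk W\ge4$, then $\spn{W'}$ has codimension at
least two in $\spn K$. Some hyperplane of $\spn K$ then contains $W'$ and a
vector of $W\setminus\spn{W'}$. The set $N$ of vectors of $K$ outside this
hyperplane has one or two members, and $\lambda(N)<|N|$ in $K$. As $|K|\ge4$,
this contradicts 3-connectivity. Thus $\rk W\le3$.

This excludes the last case of Theorem~\ref{thm:Seymour}(3).
\qed
\end{proof}

Given any five elements, either a side or its complement avoids three of them.
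Ten calls to Algorithm~\ref{alg:lines} therefore account for all sides. This is
of little use if one of the triples lies in a small side, since that triple has
a huge line. In the cycle matroid of a large $K_{3,t}$, every triple lies in a
small side. The next lemma will show that when many triples do, a balanced side
can be found by binary search.

\begin{lemma}\label{lem:triples}
Let $U$ be a small side with at least two elements, let $s\notin U$, and suppose
that every $(U\cup\{s\})$-line is small. If three elements are chosen
independently and uniformly at random, then the probability that they are
distinct and lie in a common small side is at most $13\delta$.
\end{lemma}
\begin{proof}
Fix distinct $a,b\in U$. For each $e\in\{a,b,s\}$, let $X_e$ be a small side of
maximum size that contains $e$. With probability at least $1-12\delta$, the
chosen elements $u_1,u_2,u_3$ all avoid $U\cup X_a\cup X_b\cup X_s$. Suppose
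that they do, that they are distinct, and that $Z$ is a minimal small side that
contains them.

If $Z$ contains some $e\in\{a,b,s\}$, then $|X_e|\ge|Z|$, so
$|X_e\setminus Z|\ge|Z\setminus X_e|\ge3$. By Lemma~\ref{lem:uncross},
$Z\setminus X_e$ is a side, contradicting the minimality of $Z$. Hence $Z$
avoids $a$, $b$ and $s$. Now $|U\setminus Z|\ge2$, so $Z\setminus U$ is a side,
and $Z$ is disjoint from $U$ by minimality. It follows that $u_3$ lies on the
$(U\cup\{s\})$-line through $u_1$ and $u_2$, which has probability less than
$\delta$.
\qed
\end{proof}

In the following algorithm, to {\em try} a set $Y$ means to return
$\{Y,E\setminus Y\}$ if $\lambda(Y)\le2$, and to give up otherwise. The
algorithm also gives up if a call to longLines does.

\begin{algo}\label{alg:sides}
Find a complete collection of sides.
\begin{tabbing}
xxx\=xxx\=xxx\=\kill
findSides($A$)\\
\>1.\> Order $E$ as $(e_1,\ldots,e_n)$, and let $S_j=\{e_1,\ldots,e_j\}$.\\
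\>\> By binary search with longLines, find $j\ge2$ such that there is\\
\>\>\> a huge $S_j$-line $H$, but no huge $S_{j+1}$-line.\\
\>\> Let $U=E\setminus H$ and $s=e_{j+1}$.\\
\>\> If longLines($U\cup\{s\}$) reports a balanced set, try it.\\
\>2.\> Choose five elements independently and uniformly at random.\\
\>\> Give up unless they are distinct.\\
\>\> Let $\cal F$ be the list of sets reported by longLines for their ten triples.\\
\>\> If a member of $\cal F$ is balanced, try it. If one is huge, give up.\\
\>3.\> For each $Z$ in $\cal F$, in nonincreasing order of size\\
\>\>\> If $Z$ has at least four unmarked elements, let them be the\\
\>\>\> next set $Y_i$, and mark them.\\
\>4.\> If every $Y_i$ is a side, and the blocks contained in each member\\
\>\>\> of $\cal F$ have total weight at most three, return the sets $Y_i$.\\
\>\> Otherwise, give up.
\end{tabbing}
\end{algo}

\begin{lemma}\label{lem:sides}
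Any collection returned by Algorithm~\ref{alg:sides} is complete. The algorithm
gives up with probability at most $1/2$, and it takes $\tO(wrn)$ time.
\end{lemma}
\begin{proof}
For the first claim, we need only consider a collection returned in Step~4. Its
members are small sides. Let a union of blocks be a side. Either it or its
complement avoids three of the five chosen elements; call that set $X$. If
$|X|\le3$, its weight is at most three. Otherwise, $X$ lies in a long line of
that triple, and hence in a member of $\cal F$, by Lemma~\ref{lem:lines}. The
test in Step~4 then bounds its weight by three.

There are at most $\log_2n+12$ calls to longLines. Assume that each of them
reports exactly the long lines. The set $E\setminus S_2$ is a huge $S_2$-line,
and there is no huge $S_n$-line, so the binary search succeeds. The set $U$ is a
small side that contains $S_j$ but not $s$. Since $U\cup\{s\}$ contains
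$S_{j+1}$, none of its lines is huge. If the algorithm reaches Step~2, these
lines are all small, so Lemma~\ref{lem:triples} applies. The complement of a
huge line of a triple is a small side that contains the triple. Step~2 therefore
gives up with probability at most $130\delta+10/n$.

We show next that Step~4 does not give up. When it is reached, every member of
$\cal F$ is small. Suppose that two different inclusion-maximal members share
two elements. Their union is a side with fewer than $2\delta n$ elements. The
complement of the union is too large to lie in a member of $\cal F$, so it
avoids none of the ten triples. The union therefore avoids one and lies in a
member of $\cal F$, contradicting maximality. Thus different maximal members
share at most one element.

After a member has been handled in Step~3, it has at most three unmarked
elements. The members $Z_1,\ldots,Z_p$ that give rise to $Y_1,\ldots,Y_p$ are
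therefore maximal and distinct. The set $Y_i$ is obtained from $Z_i$ by removing
$Y_1,\ldots,Y_{i-1}$, each of which has at least three elements outside $Z_i$.
By induction and Lemma~\ref{lem:uncross}(2), $Y_i$ is a side. The only block
contained in $Z_i$ is $Y_i$. Any other maximal member contains no $Y_i$ and at
most three unmarked elements. Both tests of Step~4 thus succeed.

Altogether, the probability of giving up is at most
$130\delta+(\log_2n+22)/n$, which is less than $1/2$.

The members of $\cal F$ have total size $O(rn)$, so marking elements and
counting blocks take $\tO(rn)$ time. The value $\lambda(Y)$ is the sum of the
ranks of two submatrices: the one with rows in $Y$ and columns outside it, and
the one with columns in $Y$ and rows outside it. Three steps of Gaussian
elimination on each decide whether this sum is at most two. Over a collection of
disjoint sets, this takes $O(rn)$ time. The calls to longLines dominate the
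bound.
\qed
\end{proof}

\section{Testing a Matrix for Regularity}

To {\em resolve} a binary matrix is to report correctly that it is not regular,
or else to establish that it is regular and produce a labeling. We first show
how to resolve a matrix when a labeling is already given. The width of the new
labeling will not depend on that of the given one, and this will allow us to
dispense with the assumption.

\subsection{Matrices that are given with a labeling}

\begin{lemma}\label{lem:cut}
Let $Y_1,\ldots,Y_p$ be disjoint nonempty sides of $A$ with $|T_i|\le|Y_i|$. In
$O(rn)$ time, we can compute matrices for their pieces and torso, each with at
most $r$ rows, such that:
\begin{enumerate}
\item The matrix of the $i$th piece is the submatrix of $A$ on $Y_i$, with at
most three rows and columns appended.
\item If every $\lambda(Y_i)$ is one, all of these matrices are submatrices of
$A$.
\item Labelings of width $w'$ for the pieces and $w^*$ for the torso give a
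labeling of width $w'+2w^*+2$ for $A$, in $\tO(n(w'+w^*+1))$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider one side $Y$. Put its rows and columns last, and write
\[
A=\begin{pmatrix}A_1&PQ\\ P'Q'&A_2\end{pmatrix},
\]
where $P$ and $P'$ have independent columns, and $Q$ and $Q'$ have independent
rows. The columns of $P$ and $P'$, padded with zeros, are a basis of
$\spn Y\cap\spn{E\setminus Y}$. The rows outside $Y$, together with the padded
columns of $P'$, are a basis of $\spn{E\setminus Y}$. In this basis, the matrix
of $(E\setminus Y)\cup T(Y)$ is $A_1$, with the rows of $Q'$ appended, and with
one new column for each remaining vector of $T(Y)$. The new columns include
those of $P$. The matrix of the piece $Y\cup T(Y)$ is obtained from $A_2$
symmetrically. If $\lambda(Y)=1$, the single new row or column is the
restriction of an old one, so both results are submatrices of $A$.

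We obtain the matrix $A^*$ of the torso by replacing $Y_1,\ldots,Y_p$ in turn.
By~(\ref{eq:rank}), replacing $Y_i$ does not change $\lambda(Y_j)$ for $j>i$.
It cannot enlarge the span of the complement of $Y_j$, so it does not change
$T(Y_j)$ either. The numbers of rows and of elements never increase. Factoring
the two blocks and writing the results costs $O(n)$ for each row of $Y_i$ and
$O(r)$ for each of its columns, which is $O(rn)$ in all. This proves the time
bound and the first two claims.

When $Y_i$ is replaced, each of its rows $u$ agrees, outside $Y_i$, with the sum
of a set $\sigma(u)$ of at most two new rows. Each of its columns $v$ similarly
agrees with the sum of a set $\sigma(v)$ of at most two new columns. Let
$\sigma(e)=\{e\}$ if $e$ is in no $Y_i$, and define
\[
B[u,v]=\sum_{u'\in\sigma(u)}\ \sum_{v'\in\sigma(v)}A^*[u',v'].
\]
Following the replacements in order shows that $B[u,v]=A[u,v]$, unless $u$ and
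$v$ lie in the same $Y_i$. Giving each element $e$ the symmetric difference of
the labels of $\sigma(e)$ labels $B$ with width $2w^*$. The matrix $A+B$ is zero
outside the submatrices on the sets $Y_i$. On $Y_i$, the matrix $A$ inherits a
labeling of width $w'$ from the piece, and $B$ is a sum of at most two matrices
of rank at most one, one for each new row. Using different tokens for different
$i$, we label $A+B$ with width $w'+2$. Since $A=B+(A+B)$, the third claim
follows.
\qed
\end{proof}

\begin{lemma}\label{lem:equiv}
Let $Y_1,\ldots,Y_p$ be disjoint sides of $A$. Suppose either that every
$\lambda(Y_i)$ is one, or that $A$ is 3-connected and that each $Y_i$ and its
complement have at least four elements. Then $A$ is regular if and only if the
torso and all of the pieces are regular.
\end{lemma}
\begin{proof}
Suppose that the torso and pieces are regular. Start with the torso, and add the
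pieces one at a time. Before the $i$th is added, the family contains $T_i$ and
lies in $\spn{E\setminus Y_i}$, so Theorem~\ref{thm:Seymour}(1) applies. The
final family is regular and contains $E$.

Suppose that $A$ is regular. The first case follows from Lemma~\ref{lem:cut}(2).
In the second, let $E_i$ be the set of distinct vectors of
$E\cup T_1\cup\cdots\cup T_i$. Each $E_i$ is 3-connected. The vectors of
$E_{i-1}\setminus Y_i$ span $\spn{E\setminus Y_i}$, so $Y_i$ is a side of
$E_{i-1}$, with the same set $T_i$. If $E_{i-1}$ is regular, then $Y_i\cup T_i$
and $(E_{i-1}\setminus Y_i)\cup T_i$ are regular, by
Theorem~\ref{thm:Seymour}(2), and so is their union $E_i$, by
Theorem~\ref{thm:Seymour}(1). By induction, $E_p$ is regular. It contains all
vectors of the torso and the pieces.
\qed
\end{proof}

\begin{algo}\label{alg:tri}
Resolve a 3-connected matrix, given a labeling.
\begin{tabbing}
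xxx\=xxx\=\kill
resolve3($A$)\\
\> If $n\le1200$, resolve $A$ directly and return.\\
\> Run findSides($A$) until it returns a collection $Y_1,\ldots,Y_p$.\\
\> Compute the matrices of the pieces and the torso.\\
\> If the torso has five rows, resolve it directly.\\
\> Otherwise, if it is graphic or cographic, label it by Lemma~\ref{lem:graphicLabels}.\\
\> Otherwise, report that $A$ is not regular.\\
\> Call resolve3 on each piece, after deleting columns that repeat vectors.\\
\> If the torso or a piece is not regular, report that $A$ is not regular.\\
\> Otherwise, combine their labelings by Lemma~\ref{lem:cut} and return the result.
\end{tabbing}
\end{algo}

\begin{lemma}\label{lem:tri}
Given a 3-connected matrix with a labeling of width $w$,
Algorithm~\ref{alg:tri} resolves it in $\tO(wrn)$ expected time. The labeling it
produces has width $O(\log^3n)$.
\end{lemma}
\begin{proof}
The matrices that are resolved directly have boundedly many rows, hence
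boundedly many distinct vectors and labelings of bounded width. The recursive
calls receive 3-connected matrices, by Theorem~\ref{thm:Seymour}(2). Correctness
follows from Lemmas~\ref{lem:torso}, \ref{lem:sides} and~\ref{lem:equiv}.

A piece has at most $(1-\delta)n+3\le(1-\delta/4)n$ elements, so the recursion
has depth $O(\log n)$. By Lemma~\ref{lem:cut}(1), we can pass each piece a
labeling whose width exceeds that of its parent by at most three. The labelings
passed down thus have width $w+O(\log n)$. On the way back, restoring the at
most three deleted columns adds at most three to the width, and
Lemma~\ref{lem:cut}(3) adds $O(\log^2n)$. The final width is $O(\log^3n)$.

The $i$th piece has at most $|Y_i|+3$ elements, and
$\sum_i(|Y_i|-3)\le n-6$. For $p\ge2$ this holds because the $Y_i$ are disjoint,
and for $p=1$ because $Y_1$ is not huge. By induction, the sum of $|Y|-3$ over
all sides cut off at one depth of the recursion is at most $n-6$. Since
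$|Y|+3\le7(|Y|-3)$, the matrices at one depth have at most $7n$ elements in all.
A call with $n'$ elements has at most $r$ rows, and takes $\tO(wrn')$ expected
time apart from its recursive calls, by Lemmas~\ref{lem:graphicLabels},
\ref{lem:sides} and~\ref{lem:cut}. Summing over the calls gives the bound.
\qed
\end{proof}

To remove the assumption of 3-connectivity, we use Cunningham's split
decomposition~\cite{Cun82}, which can be computed in linear
time~\cite{Dah00,CMR12}. Applied to the graph of a matrix, when that graph is
connected and has at least three vertices, it gives a tree whose leaves are the
elements and which has the following property. At each internal node, the leaf
sets of the branches have $\lambda=1$, and the matrix of their torso is
3-connected or has a single row or a single column. The graphs of their pieces
are again connected.

\begin{lemma}\label{lem:general}
Any binary matrix that is given with a labeling of width $w\ge1$ can be resolved
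in $\tO(wrn)$ expected time. The labeling produced has width $O(\log^4n)$.
\end{lemma}
\begin{proof}
The components of the graph can be handled separately, with disjoint tokens, so
assume that it is connected. If $n\le1200$, resolve the matrix directly.
Otherwise, find a node of the split decomposition at which every branch has at
most $n/2$ leaves. Let $Y_1,\ldots,Y_p$ be the leaf sets of those branches that
have at least two leaves.

By Lemma~\ref{lem:cut}(2), the pieces and the torso inherit the given labeling.
If the torso has a single row or column, it is regular and has a labeling of
width one. Otherwise, resolve it by Lemma~\ref{lem:tri}. Resolve the pieces
recursively, and combine the results by Lemmas~\ref{lem:cut}
and~\ref{lem:equiv}.

A piece has at most $n/2+1$ elements, so the depth is $O(\log n)$. Each level
adds $O(\log^3n)$ to the width. Since $\sum_i(|Y_i|-1)\le n-2$ and
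$|Y_i|+1\le3(|Y_i|-1)$, the matrices at one depth have at most $3n$ elements in
all, and so do their torsos. Each level therefore takes $\tO(wrn)$ expected
time.
\qed
\end{proof}

\subsection{Arbitrary matrices}

\begin{algo}\label{alg:main}
Resolve a binary matrix.
\begin{tabbing}
xxx\=xxx\=\kill
resolve($A$)\\
\> If $A$ has one entry, resolve it directly and return.\\
\> Transpose $A$ if necessary, so that $r\le c$.\\
\> Divide the columns into halves, giving $A=(A'\ A'')$.\\
\> Call resolve($A'$) and resolve($A''$).\\
\> If either is not regular, report that $A$ is not regular.\\
\> Otherwise, label $A$ with the disjoint union of their labelings,\\
\>\> apply Lemma~\ref{lem:general}, and return its result.
\end{tabbing}
\end{algo}

\begin{lemma}\label{lem:main}
Algorithm~\ref{alg:main} resolves an $r\times c$ binary matrix in $\tO(rc)$
expected time.
\end{lemma}
\begin{proof}
Correctness follows from Lemma~\ref{lem:general}, since submatrices of a regular
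matrix are regular. Every labeling that is returned has width $O(\log^4n)$,
whatever the width of the labeling that was used to obtain it. The union of two
of them therefore has width $O(\log^4n)$ as well. Since $n\le2c$, a call takes
$\tO(rc)$ expected time apart from its two recursive calls. The recursion has
depth $O(\log(rc))$, and the matrices at one depth occupy disjoint sets of
entries of the input.
\qed
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. Given $M$, reject it if it
has an entry outside $\{0,1,-1\}$, or if Algorithm~\ref{alg:main} finds that its
support is not regular. Otherwise, apply Lemma~\ref{lem:signs}. The random
choices affect only the running time, because Algorithm~\ref{alg:sides} never
returns a collection that is not complete.

\section{Finding a Minimal Forbidden Submatrix}

Lindzey and McConnell isolate rows of a Tucker submatrix by repeatedly finding a
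shortest prefix of rows that lacks the consecutive-ones property and moving its
last row to the front~\cite{LM13}. Their method applies to total unimodularity,
with binary search and Theorem~\ref{thm:main} in the role of the incremental
test of Booth and Lueker.

\begin{algo}\label{alg:rows}
(See Lemma~\ref{lem:rows}.)
\begin{tabbing}
xxx\=xxx\=xxx\=\kill
neededRows($M$)\\
\> For $i=0,1,2,\ldots$\\
\>\> By binary search, find the shortest prefix $(R_1,\ldots,R_j)$ of the\\
\>\>\> rows of $M$ that is not totally unimodular.\\
\>\> If $j=i$, return the matrix on these rows.\\
\>\> Replace $M$ with the matrix on $(R_j,R_1,\ldots,R_{j-1})$.
\end{tabbing}
\end{algo}

\begin{lemma}\label{lem:rows}
If $M$ is not totally unimodular, Algorithm~\ref{alg:rows} returns a matrix that
is not totally unimodular, but becomes so when any row is deleted. If this
matrix has $k$ rows, the algorithm takes $\tO(krc)$ expected time.
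\end{lemma}
\begin{proof}
We claim that at the start of iteration $i$, the matrix $M$ is not totally
unimodular, but becomes so when any of its first $i$ rows is deleted. This holds
for $i=0$. If it holds for $i$, then $j\ge i$, and if $j=i$, the returned matrix
is as required. If $j>i$, deleting $R_j$ from the new matrix leaves a totally
unimodular one, by the choice of $j$. So does deleting one of $R_1,\ldots,R_i$,
by the claim for $i$. The claim therefore holds for $i+1$. There are $k+1$
iterations, each of which makes a logarithmic number of tests.
\qed
\end{proof}

Apply Algorithm~\ref{alg:rows} to $M$, and then to the transpose of the result.
The submatrix that remains is not totally unimodular, and deleting any of its
rows or columns makes it so. It is therefore a minimal forbidden submatrix.
Since such a matrix is square, both applications take $\tO(krc)$ expected time,
where $k$ is its order. This proves Theorem~\ref{thm:forbidden}.

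\begin{thebibliography}{10}

\bibitem{AF22}
M.~Aprile and S.~Fiorini.
\newblock Regular matroids have polynomial extension complexity.
\newblock {\em Mathematics of Operations Research}, 47:540--559, 2022.

\bibitem{BW88}
R.~E. Bixby and D.~K. Wagner.
\newblock An almost linear-time algorithm for graph realization.
\newblock {\em Mathematics of Operations Research}, 13:99--123, 1988.

\bibitem{BL76}
K.~S. Booth and G.~S. Lueker.
\newblock Testing for the consecutive ones property, interval graphs, and graph
planarity using {PQ}-tree algorithms.
\newblock {\em J. Comput. System Sci.}, 13:335--379, 1976.

\bibitem{Bry75}
T.~Brylawski.
\newblock Modular constructions for combinatorial geometries.
\newblock {\em Trans. Amer. Math. Soc.}, 203:1--44, 1975.

\bibitem{Cam65}
P.~Camion.
\newblock Characterization of totally unimodular matrices.
\newblock {\em Proc. Amer. Math. Soc.}, 16:1068--1073, 1965.

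\bibitem{CMR12}
P.~Charbit, F.~de~Montgolfier, and M.~Raffinot.
\newblock Linear time split decomposition revisited.
\newblock {\em SIAM J. Discrete Math.}, 26:499--514, 2012.

\bibitem{CEK02}
L.~Chen, W.~Eberly, E.~Kaltofen, B.~D. Saunders, W.~J. Turner, and G.~Villard.
\newblock Efficient matrix preconditioners for black box linear algebra.
\newblock {\em Linear Algebra and its Applications}, 343--344:119--146, 2002.

\bibitem{CLL13}
H.~Y. Cheung, L.~C. Lau, and K.~M. Leung.
\newblock Graph connectivities, network coding, and expander graphs.
\newblock {\em SIAM J. Comput.}, 42:733--751, 2013.

\bibitem{Cun82}
W.~H. Cunningham.
\newblock Decomposition of directed graphs.
\newblock {\em SIAM J. Algebraic Discrete Methods}, 3:214--228, 1982.

\bibitem{Dah00}
E.~Dahlhaus.
\newblock Parallel algorithms for hierarchical clustering and applications to
split decomposition and parity graph recognition.
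\newblock {\em J. Algorithms}, 36:205--240, 2000.

\bibitem{Edm70}
J.~Edmonds.
\newblock Submodular functions, matroids, and certain polyhedra.
\newblock In {\em Combinatorial Structures and Their Applications}, pages
69--87. Gordon and Breach, New York, 1970.

\bibitem{Fuj80}
S.~Fujishige.
\newblock An efficient {PQ}-graph algorithm for solving the graph-realization
problem.
\newblock {\em J. Comput. System Sci.}, 21:63--86, 1980.

\bibitem{FG65}
D.~R. Fulkerson and O.~A. Gross.
\newblock Incidence matrices and interval graphs.
\newblock {\em Pacific J. Math.}, 15:835--855, 1965.

\bibitem{Gro16}
M.~Grohe.
\newblock Quasi-4-connected components.
\newblock In {\em Proceedings of the 43rd International Colloquium on Automata,
Languages, and Programming (ICALP)}, 2016.

\bibitem{Har09}
N.~J.~A. Harvey.
\newblock Algebraic algorithms for matching and matroid problems.
\newblock {\em SIAM J. Comput.}, 39:679--702, 2009.

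\bibitem{LM13}
N.~Lindzey and R.~M. McConnell.
\newblock On finding {L}ekkerkerker-{B}oland subgraphs.
\newblock arXiv:1303.1840, 2013.

\bibitem{LLW88}
N.~Linial, L.~Lov\'asz, and A.~Wigderson.
\newblock Rubber bands, convex embeddings and graph connectivity.
\newblock {\em Combinatorica}, 8:91--102, 1988.

\bibitem{Oxl11}
J.~Oxley.
\newblock {\em Matroid Theory}.
\newblock Oxford University Press, second edition, 2011.

\bibitem{Sch86}
A.~Schrijver.
\newblock {\em Theory of Linear and Integer Programming}.
\newblock Wiley, Chichester, 1986.

\bibitem{Sch80}
J.~T. Schwartz.
\newblock Fast probabilistic algorithms for verification of polynomial
identities.
\newblock {\em J. ACM}, 27:701--717, 1980.

\bibitem{Sey80}
P.~D. Seymour.
\newblock Decomposition of regular matroids.
\newblock {\em Journal of Combinatorial Theory, Series B}, 28:305--359, 1980.

\bibitem{ST83}
D.~D. Sleator and R.~E. Tarjan.
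\newblock A data structure for dynamic trees.
\newblock {\em J. Comput. System Sci.}, 26:362--391, 1983.

\bibitem{Tru90}
K.~Truemper.
\newblock A decomposition theory for matroids. {V}. {T}esting of matrix total
unimodularity.
\newblock {\em Journal of Combinatorial Theory, Series B}, 49:241--281, 1990.

\bibitem{Tuck72}
A.~Tucker.
\newblock A structure theorem for the consecutive 1's property.
\newblock {\em Journal of Combinatorial Theory, Series B}, 12:153--162, 1972.

\bibitem{WT13}
M.~Walter and K.~Truemper.
\newblock Implementation of a unimodularity test.
\newblock {\em Mathematical Programming Computation}, 5:57--73, 2013.

\bibitem{Wie86}
D.~H. Wiedemann.
\newblock Solving sparse linear equations over finite fields.
\newblock {\em IEEE Transactions on Information Theory}, 32:54--62, 1986.

\end{thebibliography}
\end{document}
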